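# Semiorthogonal decompositions of weak del Pezzo surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every admissible subcategory of the derived category of a complex weak del Pezzo surface is generated by an exceptional collection. We also prove the Ishii–Okawa–Uehara conjecture for these surfaces, including the transitivity of the braid group action on full exceptional collections. Together these results classify all semiorthogonal decompositions.

## 1. Introduction

Let $X$ be a complex weak del Pezzo surface, that is, a smooth projective surface with $-K$ nef and big. Put $d=K^2$ and $D(X)=D^b(\operatorname{Coh}X)$. Let $\mathrm{Br}$ be the group generated by the spherical twists $T_{\mathcal O_C(a)}$, for $(-2)$-curves $C$ and $a\in\mathbb Z$. Let $\mathrm{Br}_0$ be the subgroup acting trivially on $K_0(X)$.

### Previous results

*Admissible subcategories.* Pirozhkov [Pi] proved that every admissible subcategory of $D(\mathbb P^2)$ is generated by an exceptional collection. For the other del Pezzo surfaces he proved the weaker statement that there are no phantoms. Borisov–Kemboi [BK] and Ma–Xiong–Yang [MXY, Appendix B] extended the absence of phantoms to surfaces with a smooth anticanonical divisor. To my knowledge, the classification was open for every weak del Pezzo surface other than $\mathbb P^2$, including $\mathbb P^1\times\mathbb P^1$.

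*Exceptional collections.* Kuleshov–Orlov [KO] described the exceptional objects on del Pezzo surfaces. They proved that exceptional collections extend to full ones, and that full ones are related by mutations and shifts, as conjectured by Bondal–Polishchuk. Ishii–Okawa–Uehara [IOU, Conjecture 1.3] conjectured the analogous statements for all weak del Pezzo surfaces and proved them for $\mathbb F_2$. Partial results for sheaves are in [Ku, CJ], and Krah [Kr] proved numerical transitivity. Transitivity fails for some weak Fano threefolds [No].

### New results

**Theorem A.** *Every admissible subcategory of $D(X)$ is generated by an exceptional collection.*

**Theorem B.**

1. *Every exceptional object has the form $T_{L_n}\cdots T_{L_1}(F)[m]$. Here the $L_j$ are line bundles on $(-2)$-curves, and $F$ is an exceptional vector bundle or a line bundle on a $(-1)$-curve.*
2. *Two exceptional objects with the same class differ by an even shift and an element of $\mathrm{Br}_0$. If the rank is nonzero, exactly one exceptional vector bundle has this class up to sign.*
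3. *Every exceptional collection extends to a full one.*
4. *Any two full exceptional collections are related by mutations and shifts.*

Theorem B is the Ishii–Okawa–Uehara conjecture over $\mathbb C$. We do not treat positive characteristic. The two theorems immediately give the following.

**Corollary C.** *Every semiorthogonal decomposition of $D(X)$ is obtained from one fixed full exceptional collection by mutating it and then grouping consecutive members. In particular, semiorthogonal decompositions of $D(X)$ have the Jordan–Hölder property.*

### Method

Gugiatti and Rota [GR] compare mirrors of del Pezzo surfaces by recording an exceptional collection as a sequence of cycles on a genus-one fibre, whose twists factor the monodromy at infinity. They find mutations numerically and then lift them to the categories. On the algebraic side, passing to the fibre is restriction to an anticanonical curve.

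We use this idea twice. In §5 we lift numerical mutations to prove Theorem B. In §6 we view an arbitrary semiorthogonal decomposition as a factorization of the monodromy. A component without exceptional objects must contribute at least a half-turn, while the total monodromy is less than a full turn.

Projections of skyscraper sheaves are used as in [Pi]. Twisting by an extremal stable factor comes from [BDL]. The rigidity of cohomology sheaves and the sorting of collections by slope go back to [KO, IU].

Besides standard facts, we use the following results.

* **[KO]** Theorem B(3) and (4) hold for del Pezzo surfaces.
* **[IOU]** Theorem B(4) holds for $\mathbb F_2$.
* **[Kr, Theorem 1.2]** On a smooth projective surface with $\chi(\mathcal O)=1$ and $\operatorname{rk}K_0^{\rm num}\le12$, any two exceptional bases of $K_0^{\rm num}$ are related by mutations and sign changes.
* **[Ad, Proposition 2.1]**, see also [Pi, §3]. Restriction from an admissible subcategory to an anticanonical divisor is a spherical functor. In particular, its twist is an autoequivalence.

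## 2. Preliminaries

Fix a smooth curve $E\in|-K|$ and a very ample divisor $H$. Write $\bar A$ for the derived restriction of $A\in D(X)$ to $E$, and $\mathcal H^j(A)$ for its cohomology sheaves. We also write $K$ for the canonical bundle. Objects of rank zero satisfy $\chi(A,B)=-c_1(A)\cdot c_1(B)$.

### The elliptic curve

The stable sheaves on $E$ are the stable bundles and the skyscrapers $\mathcal O_x$. Each is determined by its class in $K_0(E)$.

By Atiyah's classification, every object of $D(E)$ is a direct sum of shifts of sheaves $N^{(m)}$, where $N^{(m)}$ is the indecomposable $m$-fold self-extension of a stable sheaf $N$. We have $\operatorname{End}N^{(m)}=\mathbb C[t]/t^m$ and $\ker t^j=N^{(j)}$. The groups $\operatorname{Hom}$ and $\operatorname{Ext}^1$ between $N$ and $N^{(m)}$, in either order, are one-dimensional.

A *stable object* is a shift of a stable sheaf. Its phase $\phi$ lies in $(0,1]$ for sheaves, increases with the slope, and satisfies $\phi(\mathcal O_x)=1$ and $\phi(S[1])=\phi(S)+1$. If $\phi(S)<\phi(S')<\phi(S)+1$, then $\operatorname{RHom}(S,S')$ is concentrated in degree zero. Non-isomorphic stable objects of equal phase are orthogonal. Autoequivalences permute the stable objects transitively and preserve the order of phases.

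### Restriction

There is a triangle
$$\operatorname{RHom}(A,B\otimes K)\to \operatorname{RHom}(A,B)\to\operatorname{RHom}_E(\bar A,\bar B),$$
whose first term is $\operatorname{RHom}(B,A)^*[-2]$. Call $G$ *pretilting* if $\operatorname{Hom}^j(G,G)=0$ for all $j\ne0$. The triangle gives:

* **(R1)** If $\operatorname{RHom}(B,A)=0$, then $\operatorname{RHom}(A,B)\cong\operatorname{RHom}_E(\bar A,\bar B)$.
* **(R2)** $\chi(A,B)-\chi(B,A)=\chi_E(\bar A,\bar B)$.
* **(R3)** If $G$ is pretilting, then $\operatorname{Hom}(G,G\otimes K)=0$ and $\operatorname{End}G\cong\operatorname{End}\bar G$.

By (R3), an indecomposable pretilting object restricts to a shift of some $N^{(m)}$. An exceptional object restricts to a stable object.

Call a vector bundle $F$ on $E$ *narrow* if $\operatorname{Hom}(F,F\otimes \bar K^n)=0$ for all $n\ge1$. This holds if the slopes of its indecomposable summands differ by less than $d$.

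**Lemma 2.1.** *Let $V,V'$ be torsion-free sheaves with $\bar V\cong\bar V'$ narrow. Then $\operatorname{Hom}(V,V'\otimes K)=0$. Hence $\operatorname{Ext}^2(V',V)=0$, and $\operatorname{Hom}(V,V')$ embeds in $\operatorname{Hom}_E(\bar V,\bar V')$.*

*Proof.* Divide a nonzero map $V\to V'\otimes K$ by the largest possible power of the equation of $E$. Its restriction is then a nonzero map $\bar V\to\bar V'\otimes\bar K^n$ with $n\ge1$. ∎

### Null objects

Call $A$ *null* if $\bar A=0$, that is, if its support misses $E$. The support then consists of points and $(-2)$-curves, and $A\otimes K\cong A$. The $(-2)$-curves are the simple roots of a negative definite root lattice $\Lambda$, with Weyl group $W$.

Elements of $\mathrm{Br}$ do not change restrictions to $E$. We use the standard identities (see [IU, IOU])
$$\Phi T_S\Phi^{-1}=T_{\Phi S},\qquad (T_SA)^\vee=T_{S^\vee}^{-1}(A^\vee),\qquad T_{\mathcal O_C(a-1)}T_{\mathcal O_C(a)}=\otimes\mathcal O(C).\tag{2.1}$$
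On $K_0(X)$ the twist $T_{\mathcal O_C(a)}$ acts as a reflection $s_{C,a}$, and
$$s_{C,b}=(\otimes\mathcal O((a-b)C))\circ s_{C,a}.\tag{2.2}$$
Thus $\mathrm{Br}$ acts on $K_0(X)$ through $\Lambda\rtimes W$. Here $\Lambda$ acts by tensor products, and $W$ is generated by the $s_{C,-1}$.

**Lemma 2.2.** *An admissible subcategory consisting of null objects is zero.*

*Proof.* By Serre duality its left and right orthogonals agree, so it is a direct factor of $D(X)$. The category $D(X)$ is indecomposable and contains non-null objects. ∎

**Lemma 2.3.**

(a) *A sheaf $F$ with $\operatorname{Ext}^1(F,F)=0$ has no nonzero subsheaf of finite length.*

(b) *Let $G$ be pretilting with $\bar G$ a sheaf. Then $\mathcal H^j(G)$ is null for $j\neq0$, and $\operatorname{Ext}^1(\mathcal H^i(G),\mathcal H^j(G))=0$ for all $i,j$.*

*Proof.* (a) Let $Z\subset F$ be the maximal subsheaf of finite length. Then $\operatorname{Hom}(Z,F/Z)=0=\operatorname{Ext}^2(F/Z,Z)$. Under these conditions Mukai's lemma [KO, §2] gives $\operatorname{Ext}^1(Z,Z)=0$. Since $\chi(Z,Z)=0$, we get $Z=0$.

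(b) The first claim follows from $\mathcal H^j(G)\otimes\mathcal O_E\subset\mathcal H^j(\bar G)$. In the spectral sequence
$$E_2^{p,q}=\bigoplus_i\operatorname{Ext}^p(\mathcal H^i(G),\mathcal H^{i+q}(G))\Rightarrow\operatorname{Hom}^{p+q}(G,G)$$
the column $p=1$ survives. So $E_2^{1,q}=0$ for $q\ne-1$. The group $E_2^{1,-1}$ is a quotient of the space of endomorphisms of $G$ that vanish on cohomology sheaves. Near $E$ we have $G=\mathcal H^0(G)$, so these endomorphisms restrict to zero. They vanish by (R3). ∎

**Lemma 2.4.** *Let $V$ be a pure one-dimensional sheaf, and $\Gamma$ a smooth rational curve with $c_1(V)\cdot\Gamma<0$. There is a largest $n$ with $\operatorname{Hom}(\mathcal O_\Gamma(n),V)\neq0$. For $Q=\mathcal O_\Gamma(n)$, the map $\operatorname{Hom}(Q,V)\otimes Q\to V$ is injective.*

*If moreover $\Gamma^2=-2$ and $\operatorname{Hom}(V,Q)=0$, then $T_QV$ is a sheaf with $H\cdot c_1(T_QV)<H\cdot c_1(V)$.*

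*Proof.* The curve $\Gamma$ lies in the support of $V$. So $\mathcal Hom(\mathcal O_\Gamma,V)\subset V$ is a nonzero vector bundle on $\Gamma\cong\mathbb P^1$, which proves the first two claims.

In the last case $\operatorname{Ext}^2(Q,V)=0$. The twist triangle then shows that $T_QV$ is a sheaf. Its first Chern class is $c_1(V)+(c_1(V)\cdot\Gamma)\Gamma$. ∎

## 3. Twisting pretilting objects into sheaves

For $\beta\in\operatorname{Pic}(X)_{\mathbb Q}$, define the slope of a one-dimensional null sheaf by
$$\nu(S)=\frac{\chi(S)+\beta\cdot c_1(S)}{H\cdot c_1(S)}.$$
Every pure one-dimensional null sheaf is filtered by $\nu$-stable sheaves of non-increasing slopes. Write $\nu^+$ for the largest of these slopes. Tensoring with $\mathcal O(H)$ adds $1$ to all slopes.

**Lemma 3.1.** *Every stable null sheaf $S$ is spherical, and $T_S\in\mathrm{Br}$. Up to tensoring with powers of $\mathcal O(H)$ there are finitely many such sheaves. For general $\beta$, non-isomorphic ones have different slopes.*

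*Proof.* We have $2-\dim\operatorname{Ext}^1(S,S)=-c_1(S)^2\ge2$. So $S$ is spherical and $c_1(S)$ is a positive root. Two stable null sheaves with the same $c_1$ and $\chi$ have Euler pairing $2$. There is therefore a nonzero map between them, and they are isomorphic. The positive roots are finite in number and pairwise non-proportional. This proves the last two claims.

Now let $S$ be any spherical null sheaf. It is pure by Lemma 2.3(a). Choose a $(-2)$-curve $\Gamma$ with $c_1(S)\cdot\Gamma<0$, and $Q\subset S$ as in Lemma 2.4. If $\operatorname{Hom}(S,Q)\ne0$, then $S=Q$ because $S$ is simple. Otherwise $T_QS$ is a spherical null sheaf of smaller degree. By induction $S$ lies in the $\mathrm{Br}$-orbit of some $\mathcal O_C(a)$, so $T_S\in\mathrm{Br}$ by (2.1). ∎

Fix such a general $\beta$. The slopes of stable null sheaves form a finite union of cosets of $\mathbb Z$.

**Proposition 3.2.** *Let $G\in D^{\le c}(X)$ be pretilting, with $\bar G$ a torsion sheaf or a narrow bundle. Then $\Phi G\in D^{[0,c]}(X)$ for some $\Phi\in\mathrm{Br}$. In the bundle case we can also make $\mathcal H^0(\Phi G)$ torsion-free.*

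*Proof.* Assume $G\neq0$ and write $\mathcal H^j=\mathcal H^j(G)$. Let $a\le0$ be the lowest degree with $\mathcal H^a\neq0$, and let $M$ be the maximal null subsheaf of $\mathcal H^a$.

If $a<0$, then $M=\mathcal H^a$. In the bundle case $G$ is locally free near $E$, so for $a=0$ the sheaf $M$ is the torsion of $\mathcal H^0$. We may therefore assume that $M\ne0$, and that $\bar G$ is a bundle if $a=0$. It suffices to make the maximal null subsheaf in degree $a$ vanish while staying in $D^{[a,c]}$.

By Lemma 2.3, $M$ is pure of dimension one. Let $J$ be its support. Let $b$ be the largest degree for which $\operatorname{Supp}\mathcal H^b$ meets $J$, and put $P=\mathcal H^b$. Choose a stable $S\subset M$ with $\nu(S)=\nu^+(M)$, and put $G'=T_SG$. By Serre duality the twist triangle reads
$$G\to G'\to\bigoplus_k\operatorname{Hom}(G,S[k+1])^*\otimes S[k].\tag{3.1}$$

*Step 1: $\operatorname{Ext}^1(P,M)=0$.* For $a<0$ this is Lemma 2.3(b). For $a=0$, put $V=\mathcal H^0/M$. By the same lemma, $\operatorname{Ext}^1(P,M)$ is the cokernel of
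$$\operatorname{Hom}(P,\mathcal H^0)\to\operatorname{Hom}(P,V).$$
If $b>0$, the target is zero. If $b=0$, the target is $\operatorname{End}V$, which embeds in $\operatorname{End}\bar G$ by Lemma 2.1. The map is then surjective by (R3).

*Step 2: the effect in low degrees.* The first Harder–Narasimhan piece of $M$ is a direct sum of copies of $S$. So $\operatorname{Hom}(S,\mathcal H^a)\otimes S\to\mathcal H^a$ is injective, and $G'\in D^{\ge a}$.

Let $M'$ be the maximal null subsheaf of $\mathcal H^a(G')$. Its support lies in $J$. We claim that $M'=0$ or $\nu^+(M')<\nu^+(M)$. It suffices to show
$$\operatorname{Hom}(T_S^{-1}S',G[a])=0$$
for every stable null $S'$ with $\nu(S')\ge\nu(S)$. For $S'=S$ this follows from $T_S^{-1}S=S[1]$.

Otherwise $\nu(S')>\nu(S)$, so $\operatorname{Hom}(S',S)=0$. Then $T_S^{-1}S'\in D^{\le0}$, and $U=\mathcal H^0(T_S^{-1}S')$ is an extension of $S'$ by copies of $S$. Thus $U$ has no nonzero map to a stable sheaf of slope less than $\nu(S)$. Also
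$$\operatorname{Hom}(U,S)=\operatorname{Hom}(S',T_SS)=\operatorname{Hom}(S',S[-1])=0.$$
Hence $\operatorname{Hom}(T_S^{-1}S',G[a])=\operatorname{Hom}(U,M)=0$.

*Step 3: the effect in high degrees.* The cohomology of $G$ above degree $b$ is supported away from $J$. So $\operatorname{Hom}(G,S[k])=0$ for $k<-b$, and $\operatorname{Hom}(G,S[-b])=\operatorname{Hom}(P,S)$. There is also an exact sequence
$$0\to\operatorname{Ext}^1(P,S)\to\operatorname{Hom}(G,S[1-b])\to\operatorname{Hom}(\mathcal H^{b-1},S).$$

Every map $G\to S[k]$ vanishes on cohomology sheaves. Indeed, the map $S[k]\to G[a+k]$ is injective on cohomology, and the composite $G\to G[a+k]$ is zero. For $a+k\neq0$ this is because $G$ is pretilting, and for $a+k=0$ it follows from (R3).

Therefore $\operatorname{Hom}(G,S[-b])=0$ and $\operatorname{Hom}(G,S[1-b])=\operatorname{Ext}^1(P,S)$. By (3.1), $G'$ and $G$ have the same cohomology above degree $b$. In particular $G'\in D^{\le c}$. We also get an exact sequence
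$$P\to\mathcal H^b(G')\to\operatorname{Ext}^1(P,S)^*\otimes S\to0.\tag{3.2}$$

*Step 4: termination.* Repeat the operation, and suppose $M$ never becomes zero. By Step 2, $\nu^+(M)\to-\infty$. The set $J$ can only shrink, so it is eventually constant. After that $b\geq a$ can only decrease, so it too is eventually constant.

At such a stage, choose $\nu_0$ so that
$$\operatorname{Hom}(P,S')=0\quad\text{for all stable null }S'\text{ with }\nu(S')<\nu_0.\tag{3.3}$$
This is possible by Lemma 3.1, since for each $S'$ we have $\operatorname{Hom}(P,S'(-nH))=0$ for $n\gg0$.

Property (3.3) persists at all later stages, by (3.2). This is clear when $\nu(S)\ge\nu_0$. When $\nu(S)<\nu_0$, it gives $\operatorname{Hom}(P,M/S)=0$, and then $\operatorname{Ext}^1(P,S)=0$ by Step 1.

Eventually $\nu^+(M)+1<\nu_0$, so $\operatorname{Hom}(P,M(H))=0$. Choose $Y\in|H|$ passing through a point of $J\cap\operatorname{Supp}P$ and containing no $(-2)$-curve. The sequence $0\to M\to M(H)\to M(H)|_Y\to0$ gives
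$$0\ne\operatorname{Hom}(P,M(H)|_Y)\subset\operatorname{Ext}^1(P,M).$$
This contradicts Step 1. ∎

**Theorem 3.3.** *Let $G$ be pretilting.*

(a) *If $\bar G$ is a torsion sheaf, then $\Phi G$ is a sheaf for some $\Phi\in\mathrm{Br}$.*

(b) *If $\bar G$ is a narrow bundle, then $\Phi G$ is a vector bundle for some $\Phi\in\mathrm{Br}_0$. Up to isomorphism, this bundle depends only on $[G]\in K_0(X)$ and $\bar G$.*

*Proof.* By (2.1), derived duality carries $\mathrm{Br}$-orbits to $\mathrm{Br}$-orbits.

(a) By Proposition 3.2 we may assume $G\in D^{\ge0}$. Its nonzero cohomology sheaves are pure of dimension one by Lemma 2.3, so $G^\vee[1]\in D^{\le0}$. Proposition 3.2 with $c=0$ turns $G^\vee[1]$ into a pure one-dimensional sheaf. Dualize back.

(b) We may assume that $G\in D^{\ge0}$ and that $\mathcal H^0(G)$ is torsion-free. The other cohomology sheaves are pure of dimension one or zero. So $G^\vee\in D^{\le1}$, and $\mathcal H^1(G^\vee)$ is a subquotient of $\mathcal Ext^1(\mathcal H^0(G),\mathcal O)$. It has finite length, and so it vanishes by Lemma 2.3.

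Proposition 3.2 with $c=0$ now turns $G^\vee$ into a torsion-free sheaf $F$. The same argument gives $\mathcal Ext^1(F,\mathcal O)=0$, so $F$ is locally free. Dualizing back, the $\mathrm{Br}$-orbit of $G$ contains a vector bundle $V$.

To replace $\mathrm{Br}$ by $\mathrm{Br}_0$, it suffices to lift each $s_{C,b}$ to an element of $\mathrm{Br}$ taking $V$ to a bundle. Lemma 2.1 gives $\operatorname{Ext}^2(V,V(-C))=0$. Together with $\operatorname{Ext}^1(V,V)=0$, this shows that $V|_C$ is rigid. So $V|_C=\mathcal O_C(a)^p\oplus\mathcal O_C(a+1)^q$, and
$$T_{\mathcal O_C(a)}^{-1}V=\ker(V\to\mathcal O_C(a)^p)$$
is locally free. By (2.2), tensoring further by $\mathcal O((a-b)C)$ gives the required lift.

Finally, let $V,V'$ be pretilting bundles with $[V]=[V']$ and $\bar V\cong\bar V'$ narrow. By Lemma 2.1 and (R3),
$$\dim\operatorname{Hom}(V,V')\ge\chi(V,V')=\chi(V,V)=\dim\operatorname{End}\bar V.$$
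So the injection $\operatorname{Hom}(V,V')\to\operatorname{Hom}_E(\bar V,\bar V')$ is onto. Lift an isomorphism. The determinant of the lift is a nonzero section of $\det V'\otimes(\det V)^{-1}\cong\mathcal O$. Hence $V\cong V'$. ∎

## 4. From pretilting objects to exceptional objects

When $X$ has $(-2)$-curves, a pretilting object need not have an exceptional summand. We show that it still forces exceptional objects into any admissible subcategory containing it.

A *block* is an exceptional collection $(Q_1,\dots,Q_m)$ whose members all restrict to the same stable sheaf $N$. A *core* of the block is an object $G\in\langle Q_1,\dots,Q_m\rangle$ such that:

* $\bar G\cong N^{(m)}$;
* for each $j$, restriction identifies $\operatorname{RHom}(Q_j,G)$ with $\operatorname{Hom}_E(N,N^{(m)})=\mathbb C$.

**Lemma 4.1.**

(a) *Every block has a pretilting core of class $\sum[Q_j]$.*

(b) *An admissible subcategory containing a core of a block contains the block.*

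*Proof.* (a) For $m=1$ take $Q_1$. In general, let $G'$ be the core already constructed for $(Q_2,\dots,Q_m)$. By (R1), $\operatorname{RHom}(Q_1,G')=\mathbb C\oplus\mathbb C[-1]$. Take the nonsplit extension $G'\to G\to Q_1$.

Then $\bar G\cong N^{(m)}$ and $\operatorname{RHom}(Q_j,G)=\operatorname{Hom}(Q_j,G')$ for all $j$. So $G$ is a core. It is an iterated extension of the $Q_j$, so $\operatorname{RHom}(G,G)$ lies in degree zero.

(b) Let $\mathcal B$ be generated by the block, and let $G$ be a core. We first show:
$$B\in\mathcal B\ \text{ and }\ \operatorname{RHom}(B,G)=0\quad\Longrightarrow\quad B\text{ is null}.\tag{4.1}$$
Choose a stable object $S$ with $\operatorname{RHom}_E(N,S)=\mathbb C$, by moving the pair $(\mathcal O_E,\mathcal O_x)$ with an autoequivalence. The nonzero map $N\to S$ extends to $N^{(m)}$. The resulting natural map $\operatorname{RHom}(B,G)\to\operatorname{RHom}_E(\bar B,S)$ is an isomorphism for $B=Q_j$, hence for all $B\in\mathcal B$. Now $\bar B$ is a sum of shifts of sheaves $N^{(j)}$, and $\operatorname{Hom}(N^{(j)},S)\ne0$. This proves (4.1).

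Let $\mathcal N\ni G$ be admissible, and put $\mathcal A={}^\perp\mathcal N$. For $A\in\mathcal A$, take the triangle $A'\to A\to B$ with $A'\in{}^\perp\mathcal B$ and $B\in\mathcal B$. By (4.1), $B$ is null. Hence
$$\operatorname{Hom}(B,A'[1])=\operatorname{Hom}(A',B[1])^*=0.$$
The triangle splits, so $A',B\in\mathcal A$. Thus $\mathcal A\cap\mathcal B$ is a semiorthogonal component of $\mathcal A$ consisting of null objects. It vanishes by Lemma 2.2. So ${}^\perp\mathcal N\subset{}^\perp\mathcal B$, that is, $\mathcal B\subset\mathcal N$. ∎

**Proposition 4.2.** *A pretilting object $G$ with $\bar G\cong N^{(m)}$ is a core of a block. If $\bar G\cong\mathcal O_p$, then $G$ lies in the $\mathrm{Br}$-orbit of a line bundle on a $(-1)$-curve.*

*Proof.* We first find a sheaf $V$ in the $\mathrm{Br}$-orbit of $G$ and an exceptional sheaf $Q$ with
$$\bar Q\cong N,\qquad\chi(Q,V)\ge1,\qquad\operatorname{Hom}(Q,V\otimes K)=\operatorname{Hom}(V,Q\otimes K)=0.\tag{4.2}$$
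By (R3), any such $V$ has $\operatorname{End}V=\mathbb C[t]/t^m$ and $\chi(V,V)=m$.

*Case 1: $N$ is a bundle.* Take $V$ to be a bundle, by Theorem 3.3. Put $V_j=\ker t^j$ and $F_j=V_j/V_{j-1}$. The map $t$ gives injections
$$F_m\hookrightarrow\dots\hookrightarrow F_1\subset V,$$
so the $F_j$ are torsion-free. By Nakayama's lemma and a rank count, $V$ is locally free over $\mathcal O_X[t]/t^m$ near $E$. So $\bar F_j\cong N$.

By Lemma 2.1, each $F_j$ is simple, $\operatorname{Ext}^2(F_i,F_j)=0$, and $\chi(F_j,F_j)\le1$. By (R2), $\chi(F_i,F_j)$ is symmetric in $i$ and $j$.

We claim that $\chi(F_i,F_j)\le0$ for $i<j$. This is clear if $\operatorname{Hom}(F_i,F_j)=0$. Otherwise some composite $F_i\to F_j\hookrightarrow F_i$ is a nonzero scalar, so $F_i\cong F_{i+1}\cong F_j$. Then $V_{i+1}/V_{i-1}$ is a self-extension of $F_i$. It is nonsplit because it restricts to $N^{(2)}$. So $\chi(F_i,F_j)=\chi(F_i,F_i)\le0$, proving the claim.

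Since $\sum_{i,j}\chi(F_i,F_j)=m$, we obtain $\chi(F_i,F_j)=\delta_{ij}$. Thus $Q=F_1$ is exceptional and $\chi(Q,V)=1$. The vanishings in (4.2) follow from Lemma 2.1 applied to the $F_j$.

*Case 2: $N=\mathcal O_p$.* By Theorem 3.3 the orbit contains sheaves, and these are pure of dimension one. Choose such a sheaf $V$ with $H\cdot c_1(V)$ minimal. By (R3), $V$ has no nonzero map to a null subsheaf of itself. So Lemma 2.4 gives $c_1(V)\cdot C\ge0$ for every $(-2)$-curve $C$.

Since $c_1(V)^2=-m$, some component $\ell$ of the support has $c_1(V)\cdot\ell<0$. It is a negative curve but not a $(-2)$-curve, so it is a $(-1)$-curve. It meets $E$ at $p$.

Take $Q=\mathcal O_\ell(n)\subset V$ as in Lemma 2.4. Then $\chi(Q,V)\ge1$. Maximality of $n$ gives $\operatorname{Hom}(Q,V\otimes K)=0$. Finally, $\operatorname{Hom}(V,Q\otimes K)\subset\operatorname{Hom}(V,V\otimes K)=0$. This proves (4.2).

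*Induction on $m$.* By (4.2), the groups $\operatorname{Ext}^2$ between $Q$ and $V$ vanish in both directions. The two $\operatorname{Hom}$ groups embed in the corresponding one-dimensional groups on $E$. Also $\chi(V,Q)=\chi(Q,V)\ge1$ by (R2). Therefore
$$\operatorname{RHom}(Q,V)=\mathbb C=\operatorname{RHom}(V,Q),$$
and both generators are nonzero on $E$.

Complete to a triangle $G'\to V\to Q$. Then $\bar G'\cong N^{(m-1)}$ and $\operatorname{RHom}(G',Q)=0$. So $\operatorname{RHom}(G',G')=\operatorname{RHom}(G',V)$ is the cone of $\operatorname{Hom}(Q,V)\to\operatorname{End}V$. This map is injective, as one sees on $E$. Hence $G'$ is pretilting.

If $m=1$, then $G'=0$ by (R3), so $V\cong Q$. This also proves the second assertion. If $m>1$, then $G'$ is a core of a block $(Q_2,\dots,Q_m)$, which lies in ${}^\perp Q$ by Lemma 4.1(b). Then $(Q,Q_2,\dots,Q_m)$ is a block with core $V$. ∎

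Applying the proposition and Lemma 4.1(b) to a shift of an indecomposable summand gives the following.

**Corollary 4.3.** *An admissible subcategory containing a nonzero pretilting object contains an exceptional object.*

## 5. Proof of Theorem B

### Parts (1) and (2)

Shift an exceptional object so that its restriction is a stable sheaf. By Theorem 3.3(b) or Proposition 4.2, it equals $\Phi F$ with $\Phi\in\mathrm{Br}$ and $F$ as in (1). By (2.1), each inverse twist is a twist composed with tensoring by a line bundle. These line bundles can be moved to the right and absorbed into $F$. This proves (1).

Exceptional objects with the same class have the same restriction up to an even shift. So for nonzero rank, (2) follows from Theorem 3.3(b).

In rank zero, write the two objects, after shifting, as $\Phi\mathcal O_\ell(a)$ and $\Phi'\mathcal O_{\ell'}(a')$. The image $w\in W$ of $\Phi'^{-1}\Phi$ takes $\ell$ to $\ell'$. Both curves meet every $(-2)$-curve non-negatively, so they lie in the same closed Weyl chamber. Hence $\ell=\ell'$, and $w$ is a product of reflections in $(-2)$-curves disjoint from $\ell$.

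It follows that $\Phi'^{-1}\Phi$ acts on $K_0(X)$ like some $\Psi\in\mathrm{Br}$ composed of twists along such curves and tensoring by a line bundle from $\Lambda$. Then $\Psi\mathcal O_\ell(a)=\mathcal O_\ell(a')$. So $\Phi'\Psi\Phi^{-1}\in\mathrm{Br}_0$ takes the first object to the second.

### Part (3)

We use induction on the Picard rank. A collection $(Q_1,\dots,Q_k)$ extends exactly when its orthogonal is generated by an exceptional collection. This property is unchanged by shifts, mutations and autoequivalences. It is also unchanged by the *rotation* to $(Q_k\otimes K,Q_1,\dots,Q_{k-1})$, which replaces the orthogonal by an equivalent category.

Suppose some member has rank zero. By (1), we may assume that $Q_1=\mathcal O_\ell(-1)$. Let $\pi:X\to X'$ contract $\ell$. The other members lie in $\pi^*D(X')$, and induction applies.

Now suppose all ranks are nonzero. Shift so that each $\bar Q_j$ is a stable bundle, of slope $\mu_j$.

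*Sorting.* We can arrange
$$\mu_1\le\dots\le\mu_k<\mu_1+d.\tag{5.1}$$
If an adjacent pair $(A,B)$ has $\mu(A)>\mu(B)$, then $\chi(A,B)<0$ by (R1). Up to shift, its right mutation is $(B,A')$ with $[A']=[A]-\chi(A,B)[B]$. Hence $\mu(B)<\mu(A')<\mu(A)$. By such moves, bring the first member of least slope to the front, and repeat with the rest. This sorts the slopes.

If $\mu_k\ge\mu_1+d$, rotate, and move the new first member to the right as long as its slope exceeds that of its right neighbour. The result is sorted and has the same least slope. The sum of the slopes has dropped by at least $d$. So we reach (5.1) in finitely many steps.

By (R1), members of equal slope with non-isomorphic restrictions are mutually orthogonal. After transpositions, the collection is therefore a concatenation of blocks with pairwise non-isomorphic restrictions. Let $G$ be the direct sum of their cores from Lemma 4.1(a). By (R1) and (5.1), $G$ is pretilting and $\bar G$ is narrow.

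*A numerical model.* The surface $X$ is a fibre of a smooth projective family over a smooth curve whose general fibre $X_t$ is del Pezzo. After an étale base change the $Q_j$ deform, since their self-Exts vanish in nonzero degrees [Li]. By semicontinuity they remain an exceptional collection. By [KO], this collection extends to a full one on $X_t$.

Parallel transport identifies $K_0(X_t)$ with $K_0(X)$ isometrically. So $([Q_1],\dots,[Q_k])$ is the beginning of an exceptional basis of $K_0(X)$. The rational surface $X$ has a full exceptional collection. By [Kr], we can mutate and shift it so that its first $k$ members $Q'_j$ satisfy $[Q'_j]=[Q_j]$. After even shifts, $\bar Q'_j\cong\bar Q_j$.

*Lifting.* Form $G'$ from the $Q'_j$ as $G$ was formed from the $Q_j$. It is pretilting, with $[G']=[G]$ and $\bar G'\cong\bar G$. Theorem 3.3(b) gives $G\cong\Psi G'$ for some $\Psi\in\mathrm{Br}_0$. Applying Lemma 4.1(b) to each core, in both directions, we get
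$$\langle Q_1,\dots,Q_k\rangle=\langle\Psi Q'_1,\dots,\Psi Q'_k\rangle.$$
The collection on the right extends, so the one on the left does too.

### Part (4)

We again use induction on the Picard rank. If $X$ has no $(-1)$-curve, it is $\mathbb P^2$, $\mathbb P^1\times\mathbb P^1$ or $\mathbb F_2$, and the result is in [KO, IOU].

Otherwise there is a $(-1)$-curve $\ell$ with $\ell\cdot C\le1$ for all $(-2)$-curves $C$. To see this, suppose $\ell\cdot C\ge2$. The Hodge index theorem gives $d=1$ and $\ell=-K-C$. Then no $(-2)$-curve $C'$ has $C'\cdot\ell=1$. So any $(-1)$-curve on the degree two surface obtained by contracting $\ell$ lifts to a $(-1)$-curve $\ell'$ disjoint from $\ell$. If $\ell'=-K-C'$, then $0=\ell\cdot\ell'=1+C\cdot C'$, which is impossible. So $\ell'$ has the required property.

Fix such an $\ell$ and put $Q=\mathcal O_\ell(-1)$. In a full collection containing $Q$, we can mutate $Q$ to the front. The other members then form a full collection on the blow-down. By induction, all these collections lie in one orbit $\Omega$ under mutations and shifts.

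A rotation of a full collection is a composite of mutations and shifts, so tensoring with $K$ preserves every orbit. Hence $\Omega$ contains every full collection with a member $\mathcal O_\ell(a)$.

We claim that $\mathrm{Br}$ preserves $\Omega$. Let $S=\mathcal O_C(b)$. If $C\cdot\ell=0$, then $T_SQ=Q$, so $T_S\Omega=\Omega$. If $C\cdot\ell=1$, then $\operatorname{RHom}(S,Q)=\mathbb C[-1]$, and the twist triangle gives $\operatorname{RHom}(T_SQ,Q)=0$. By (3), the pair $(Q,T_SQ)$ extends to a full collection. That collection lies in both $\Omega$ and $T_S\Omega$, so these orbits are equal.

Finally, by [Kr], any full collection can be mutated and shifted to have a member of class $[Q]$. By (2), that member is $\Phi Q$ up to shift, with $\Phi\in\mathrm{Br}$. So the collection lies in $\Phi\Omega=\Omega$. ∎

## 6. Monodromy and the proof of Theorem A

Let $\mathcal N\subset D(X)$ be admissible. Let $R_{\mathcal N}:D(E)\to\mathcal N$ be right adjoint to restriction. By [Ad], there is an autoequivalence $\tau_{\mathcal N}$ of $D(E)$, the *monodromy* of $\mathcal N$, with triangles
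$$\overline{R_{\mathcal N}S}\to S\xrightarrow{\ \varepsilon\ }\tau_{\mathcal N}S.$$
For $G=R_{\mathcal N}S$, adjunction gives
$$\operatorname{RHom}(G,G)\cong\operatorname{RHom}_E(\bar G,S).\tag{6.1}$$
For the whole category, the self-intersection triangle of the divisor $E$ gives $\tau_{D(X)}S=S\otimes\bar K[2]$.

Monodromies compose (compare [HLS]). If $\mathcal C=\langle\mathcal A,\mathcal B\rangle$, then
$$\tau_{\mathcal C}S\cong\tau_{\mathcal A}\tau_{\mathcal B}S.\tag{6.2}$$
Indeed, take the triangle $R_{\mathcal B}S\to R_{\mathcal C}S\to A$ with $A\in\mathcal A$. The octahedral axiom gives a triangle $\bar A\to\tau_{\mathcal B}S\to\tau_{\mathcal C}S$. By (R1), adjunction and the five lemma, its first map induces $\operatorname{RHom}(A',A)\cong\operatorname{RHom}_E(\bar A',\tau_{\mathcal B}S)$ for all $A'\in\mathcal A$. So $A=R_{\mathcal A}\tau_{\mathcal B}S$, which proves (6.2).

Call an autoequivalence $\tau$ of $D(E)$ *non-negative* if either

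* $\phi(\tau\mathcal O_x)>1$, or
* $\phi(\tau\mathcal O_x)=1$ and $\deg\tau\mathcal O_E\ge0$.

This does not depend on $x$. When $\phi(\tau\mathcal O_x)=1$, the functor $\tau$ is an automorphism of $E$ followed by tensoring with the line bundle $\tau\mathcal O_E$. Since autoequivalences preserve the order of phases, a composite of non-negative autoequivalences is non-negative.

**Lemma 6.1.** *Suppose $S$ is stable, $\phi(S)<\phi(\tau_{\mathcal N}S)<\phi(S)+1$, and $\varepsilon:S\to\tau_{\mathcal N}S$ is nonzero. Then $\mathcal N$ contains an exceptional object.*

*Proof.* Put $G=R_{\mathcal N}S$. By (6.1), $\operatorname{RHom}(G,G)$ is the cone of $\operatorname{RHom}(\tau_{\mathcal N}S,S)\to\operatorname{RHom}(S,S)$. The source lies in degree one. In that degree the map is dual to $\mathrm{id}\mapsto\varepsilon$, so it is surjective. Thus $G$ is nonzero and pretilting, and Corollary 4.3 applies. ∎

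The group $\operatorname{Pic}X$ is countable. So we can fix $x\in E$ such that no $\mathcal O_E(nx)$ with $n\ge1$ is restricted from $X$. In particular, **no curve in $X$ meets $E$ exactly in the set $\{x\}$.**

**Lemma 6.2.** *The monodromy $\tau=\tau_{\mathcal N}$ is non-negative. If $\mathcal N\ne0$ and $\phi(\tau\mathcal O_x)=1$, then $\mathcal N$ contains an exceptional object.*

*Proof.* We may assume $\phi(\tau\mathcal O_x)\le1$. So $\tau\mathcal O_x=N[j]$, with $N$ a stable sheaf and $j\le0$. Put $G=R_{\mathcal N}\mathcal O_x$.

Suppose $\varepsilon:\mathcal O_x\to N[j]$ is zero. Then $\bar G=\mathcal O_x\oplus N[j-1]$, and $\operatorname{Hom}^2(G,G)=0$ by (6.1).

If $N=\mathcal O_x$, then $x$ is an isolated point of $\operatorname{Supp}G$, by the choice of $x$. So $G$ has a nonzero summand supported at $x$. Serre duality gives $\operatorname{Hom}^2(G,G)\ne0$, a contradiction.

If $N\ne\mathcal O_x$, the minimal free complex of $G$ at $x$ begins with
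$$\mathcal O_{X,x}\xrightarrow{f}\mathcal O_{X,x}$$
in degrees $-1$ and $0$. Here $f\ne0$, since $\mathcal H^{-1}(\bar G)=0$. So the next differential vanishes, and $\mathcal H^0(G)_x=\mathcal O_{X,x}/(f)$. The support of $\mathcal H^0(G)$ thus contains a curve through $x$. But it meets $E$ only in $\operatorname{Supp}\mathcal H^0(\bar G)=\{x\}$, again a contradiction.

So $\varepsilon\ne0$. As $j\le0$, it is an isomorphism, and $G=0$ by (6.1). Hence every $A\in\mathcal N$ has $\operatorname{RHom}_E(\bar A,\mathcal O_x)=0$, so $\bar A$ has finite support. It follows that $\mathcal O_E\to\tau\mathcal O_E$ is generically an isomorphism. Thus $\deg\tau\mathcal O_E\ge0$, and $\tau$ is non-negative.

If this degree is positive, Lemma 6.1 applies. If it is zero, then $R_{\mathcal N}\mathcal O_E=0$ by (6.1). Every $A\in\mathcal N$ then has $\operatorname{RHom}_E(\bar A,\mathcal O_E)=0$ with $\bar A$ of finite support, so $A$ is null. By Lemma 2.2, $\mathcal N=0$. ∎

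**Proposition 6.3.** *If $\mathcal N\ne0$ contains no exceptional object, then $\tau_{\mathcal N}[-1]$ is non-negative.*

*Proof.* Write $\tau=\tau_{\mathcal N}$. By Lemma 6.2, $\phi(\tau\mathcal O_x)>1$. We must exclude two cases.

*Case 1: $\phi(\tau\mathcal O_x)<2$.* Then $\tau\mathcal O_x=N[1]$, with $N$ a stable bundle of some rank $r$. Put $G=R_{\mathcal N}\mathcal O_x$. By Lemma 6.1, $\varepsilon=0$, so $\bar G=\mathcal O_x\oplus N$.

By (6.1), $\dim\operatorname{End}G=r+1$ and $\operatorname{Hom}^2(G,G)=0$. The latter shows that $\operatorname{End}G\to\operatorname{End}\bar G$ is injective. As $r+1\ge2$, some nonzero $u\in\operatorname{End}G$ induces zero on the quotient $N$ of $\bar G$.

In a neighbourhood of $E$, the object $G$ is a sheaf of projective dimension at most one. It is locally free along $E\setminus\{x\}$. By the choice of $x$, we can shrink the neighbourhood so that $G$ is locally free away from $x$. It is then torsion-free.

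Let $V$ be its double dual on this neighbourhood, and put $Z=V/G$. There is an exact sequence
$$0\to\mathcal Tor_1(Z,\mathcal O_E)\to\mathcal O_x\oplus N\to V|_E\to Z|_E\to0.$$
The first term is $\mathcal O_x$, and the last term has the same length. So $N\subset V|_E\subset N(x)$.

The map $u$ extends to a nonzero endomorphism of $V$ vanishing along $E$. Dividing by a maximal power of the equation of $E$, we obtain a nonzero map
$$N\to N(x)\otimes\bar K^n,\qquad n\ge1.$$
Both bundles are stable, and the slope of the target is at most that of the source. So the map is an isomorphism. Taking determinants gives $\mathcal O_E(rx)\cong\bar K^{-nr}$, contrary to the choice of $x$.

*Case 2: $\phi(\tau\mathcal O_x)=2$, and the line bundle $\tau\mathcal O_E[-1]$ has negative degree.* Choose a line bundle $S$ of degree zero on $E$ that is not restricted from $X$. Then $\tau S=N[1]$, with $N$ a line bundle of negative degree. Put $G=R_{\mathcal N}S$. By Lemma 6.1, $\bar G=S\oplus N$. So $G$ is a rank two bundle near $E$. As before, $\operatorname{End}G$ embeds in $\operatorname{End}\bar G$.

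Choose a nonzero map $u_0:N\to S$ with only simple zeros. By (6.1), there is $u\in\operatorname{End}G$ with
$$\bar u=\begin{pmatrix}0&u_0\\0&\lambda\end{pmatrix}$$
for some $\lambda\in\mathbb C$. Then $u^2=\lambda u$, so $u$ has generic rank one. Near $E$ its kernel $L$ is reflexive of rank one, hence a line bundle.

We claim that $L$ is a subbundle along $E$. If $\lambda\ne0$, it is a direct summand. If $\lambda=0$, let $v=(v_1,v_2)$ generate $L$ at a point of $E$. Then $v_1,v_2$ are coprime. Since $u^2=0$, we have $u(y)=h\det(v,y)\,v$ for a regular function $h$. If $v$ vanished at the point, $u$ would vanish there to order at least two. This contradicts the choice of $u_0$ and proves the claim.

Therefore $L|_E=\ker\bar u=S$. But a line bundle on an open subset of $X$ extends to $X$. This contradicts the choice of $S$. ∎

**Proof of Theorem A.** Let $D(X)=\langle\mathcal A,\mathcal B\rangle$. The length of an exceptional collection is at most $\operatorname{rk}K_0(X)$. By splitting off exceptional objects one at a time, we can therefore write
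$$\mathcal A=\langle\mathcal A_0,\mathcal A_1\rangle,\qquad\mathcal B=\langle\mathcal B_1,\mathcal B_0\rangle.$$
Here $\mathcal A_1$ and $\mathcal B_1$ are generated by exceptional collections, while $\mathcal A_0$ and $\mathcal B_0$ contain no exceptional object. Put $\mathcal C=\langle\mathcal A_1,\mathcal B_1\rangle$.

Suppose $\mathcal A_0$ and $\mathcal B_0$ are both nonzero. By Lemma 6.2 and Proposition 6.3, the composite
$$\tau_{\mathcal A_0}[-1]\circ\tau_{\mathcal C}\circ\tau_{\mathcal B_0}[-1]$$
is non-negative. By (6.2) it acts on objects as tensoring with $\bar K$, which has degree $-d<0$. This is a contradiction.

So one of $\mathcal A_0,\mathcal B_0$ is zero, and the other is the left or right orthogonal of $\mathcal C$. By Theorem B(3), that orthogonal is generated by an exceptional collection. It contains no exceptional object, so it is zero too. Hence $\mathcal A=\mathcal A_1$. ∎
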